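\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,times,hyperref,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{notation}{Notation}

\newcommand{\Nnr}{\mathcal N_{n,r}}
\DeclareMathOperator{\ord}{ord}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}
\allowdisplaybreaks

\begin{document}

\begin{center}
\textbf{\large On the irreducibility of \boldmath $x^{n}+x^{d_{r}}+\cdots+x^{d_{1}}+1$ \unboldmath}\\[4pt]
\textbf{\large and the Odlyzko--Poonen conjecture at every density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Choose $x^{n}+x^{d_{r}}+\cdots+x^{d_{1}}+1$ at random, with $n$ and $r$ prescribed and $n>d_r>\cdots>d_1>0$. We prove, unconditionally, that it is irreducible with probability tending to $1$ whenever $r$ and $n-r$ both tend to infinity, at whatever rates. For even $r$, the probability that it is reducible is asymptotic to $\sqrt{2n/(\pi r(n-r))}$. With no condition on $r$, the probability that it has more than one non-cyclotomic irreducible factor is $O((\log n)^{6}/n)$. We also show that, for every cardinality, almost all sets of integers of diameter $n$ are determined by their differences up to translation and reflection.
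\end{abstract}

\blfootnote{2020 Mathematics Subject Classification: Primary 11R09; Secondary 11C08, 11R06, 60C05}
\blfootnote{Keywords: irreducible polynomial, $0,1$-polynomial, lacunary polynomial, homometric sets}

\section{Introduction}

For $w\in\mathbb Z[x]$ with $w(0)\ne0$, let $\widetilde w(x)=x^{\deg w}w(1/x)$, and call $w$ \textit{reciprocal} when $\widetilde w=\pm w$. The monic irreducible factors of a monic $w$ are of three kinds: cyclotomic, reciprocal but not cyclotomic, and non-reciprocal. The product of those of the third kind is the \textit{non-reciprocal part} of $w$. The product of those of the second and third kinds is its \textit{non-cyclotomic part}. Factors are counted with multiplicity, and a part is called reducible if it has at least two of them.

For integers $n\ge3$ and $0\le r\le n-1$, let $\Nnr$ consist of the $\binom{n-1}{r}$ polynomials
\[
F(x)=x^{n}+x^{d_{r}}+\cdots+x^{d_{1}}+1,\qquad n>d_{r}>\cdots>d_{1}>0,
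\]
and set
\[
\kappa=\min\{r,\,n-1-r\}.
\]
Unless we say otherwise, $F$ is chosen uniformly from $\Nnr$. All implied constants are absolute. Most of our work goes into the factors of the third kind.

\begin{theorem}\label{thm:nonrec}
There is an absolute constant $c>0$ such that the non-reciprocal part of $F$ is reducible with probability $O\big(\min\{e^{-c\kappa},\,\kappa^{6}/n\}\big)$.
\end{theorem}

Odlyzko and Poonen \cite{op} conjectured that almost all members of $\bigcup_r\Nnr$ are irreducible as $n\to\infty$. Almost all members of this union have $r\sim n/2$, so the conjecture says nothing about other densities. We are concerned with the following stronger form of it.

\begin{problem}\label{prob}
Are almost all members of $\Nnr$ irreducible whenever $\kappa\to\infty$?
\end{problem}

Some condition of this kind is needed. If $r\ge2$ is fixed and even, then $x+1$ divides a positive proportion of $\Nnr$ as $n\to\infty$.

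Earlier work treats two extremes of Problem~\ref{prob}. For $\bigcup_r\Nnr$, Konyagin \cite{konyagin} showed that the proportion of irreducible polynomials is $\gg1/\log n$, and Bary-Soroker, Koukoulopoulos and Kozma \cite{bkk} improved this to $\gg1$. Breuillard and Varj\'u \cite{bv} proved the Odlyzko--Poonen conjecture, and its analogue for other fixed distributions of the coefficients, under the Riemann hypothesis for Dedekind zeta functions. We also recall that an unconditional proof of the original conjecture was announced by C.~Kogler in 2026. We have not been able to verify that reference, and we claim no priority for the original conjecture.

At the other extreme, $r$ is fixed while $n\to\infty$. Here Schinzel \cite{schinzel} showed that the non-cyclotomic part of a lacunary polynomial is rarely reducible. Kalogirou \cite{kalogirou} showed that the probability that a lacunary $0,1$-polynomial is reducible tends to $0$ if first the degree and then the number of terms tends to infinity. We know of no earlier result, even a conditional one, in a range such as $r\approx\sqrt n$. We answer Problem~\ref{prob} in full.

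\begin{theorem}\label{thm:main}
Suppose $\kappa\ge1$. Put $\delta_r=1$ if $r$ is even and $\delta_r=0$ if $r$ is odd. Then
\[
\Pr(F\text{ is reducible})=\delta_{r}\sqrt{\frac{2n}{\pi r(n-r)}}+O\bigg(\frac1\kappa+\frac{(\log n)^{6}}{n}\bigg).
\]
In particular, $F$ is irreducible with probability $1-O(\kappa^{-1/2})$.
\end{theorem}

Once cyclotomic factors are set aside, no condition on $r$ remains.

\begin{theorem}\label{thm:noncyc}
Uniformly for $0\le r\le n-1$, with probability $1-O((\log n)^{6}/n)$ the non-cyclotomic part of $F$ is either $1$ or an irreducible non-reciprocal polynomial.
\end{theorem}

We record two consequences. The first concerns independent coefficients whose bias may depend on the degree.

\begin{corollary}\label{cor:bern}
Let $a_1,\dots,a_{n-1}\in\{0,1\}$ be independent, each equal to $1$ with probability $p=p(n)$. If $np(1-p)\to\infty$, then the probability that $x^n+a_{n-1}x^{n-1}+\cdots+a_1x+1$ is reducible is asymptotic to $(2\pi np(1-p))^{-1/2}$.
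\end{corollary}

The second concerns uniqueness in the turnpike problem, for which see \cite{rs,ssl}.

\begin{corollary}\label{cor:turn}
Among the sets $X$ with $\{0,n\}\subseteq X\subseteq\{0,1,\dots,n\}$ and $|X|=r+2$, all but a proportion $O(\min\{e^{-c\kappa},\kappa^6/n\})$ have the following property. Every set of integers with the same multiset of differences as $X$ is a translate of $X$ or of $-X$.
\end{corollary}

Here is the idea behind Theorem~\ref{thm:nonrec}. Call $W\in\Nnr$ a \textit{mate} of $F$ if
\begin{equation}\label{eq:mate}
W\widetilde W=F\widetilde F\qquad\text{and}\qquad W\notin\{F,\widetilde F\}.
\end{equation}
For instance, $(1+x+x^4)(1+x^5+x^7)$ is a mate of $(1+x+x^4)(1+x^2+x^7)$. It is known that $F$ has a mate exactly when its non-reciprocal part is reducible. Fix the coefficients of $F$ outside a window around $x^{n/2}$. Comparing terms of low degree in \eqref{eq:mate} leaves at most $2^{\kappa}$ possibilities for $W$ outside the window. We show that each possibility forces either a prescribed factor of $F$ or a prescribed quadratic relation on the coefficients inside the window. When $\kappa/n$ is below a small constant, each of these events has probability far less than $2^{-\kappa}$. For larger $\kappa$, the set $\Nnr$ is so large that we can sum over all possible factors of small Mahler measure.

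\begin{notation}
We call $1,\dots,n-1$ the \textit{slots}. If $r\le(n-1)/2$, the \textit{marks} of $F$ are the slots where its coefficient is $1$. Otherwise they are the slots where its coefficient is $0$. Thus
\begin{equation}\label{eq:marks}
F=F_{0}+\varepsilon\sum_{s\in S}x^{s},\qquad (F_0,\varepsilon)=(1+x^n,\,1)\ \text{ or }\ (1+x+\cdots+x^n,\,-1),
\end{equation}
where the set $S$ of marks is a uniformly random set of $\kappa\le(n-1)/2$ slots. We write $\|w\|^2$ for the sum of the squared moduli of the coefficients of $w$. The Mahler measure of $w=a\prod(x-\alpha_i)$ is $M(w)=|a|\prod\max\{1,|\alpha_i|\}$. It is multiplicative and satisfies $M(w)\le\|w\|$. Finally, $H(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho)$.
\end{notation}

Section~\ref{sec:prelim} contains three general lemmas. Section~\ref{sec:window} carries out the argument with the window, and Section~\ref{sec:nonrec} completes the proof of Theorem~\ref{thm:nonrec}. We deduce Theorem~\ref{thm:noncyc} in Section~\ref{sec:noncyc} and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Some remarks follow in Section~\ref{sec:end}.

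\section{Preliminaries for the proof of Theorem~\ref{thm:nonrec}}\label{sec:prelim}

Our first lemma goes back to Ljunggren \cite{ljunggren} and, for $0,1$-polynomials, to Filaseta \cite{fil} and Filaseta and Solan \cite{filsol}. See also \cite[Lemma~2.2]{fms} for the argument that the coefficients of $W$ are $0$ and $1$. We include the short proof.

\begin{lemma}\label{lem:mate}
A polynomial $F\in\Nnr$ has a mate if and only if its non-reciprocal part is reducible. Moreover, an irreducible reciprocal polynomial has the same multiplicity in $F$ as in any mate of $F$.
\end{lemma}

\begin{proof}
Suppose $W\in\Nnr$ and $W\widetilde W=F\widetilde F$. The multiplicity of an irreducible reciprocal polynomial in $F$ is half its multiplicity in $F\widetilde F$, and likewise for $W$. This gives the last assertion. If the non-reciprocal part of $F$ is $1$ or irreducible, unique factorization now forces $W\in\{F,\widetilde F\}$.

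Conversely, suppose that this part is reducible. We first write $F=uv$ with neither $u$ nor $v$ reciprocal. Let $w$ be an irreducible non-reciprocal factor of $F$. If $F/w$ is not reciprocal, take $v=w$. Otherwise $F/w=w_1\widetilde w_1w_2$, with $w_1$ irreducible and non-reciprocal and $w_2$ reciprocal. After exchanging $w_1$ and $\widetilde w_1$ if necessary, we have $w_1\ne\pm w$. Then $w\widetilde w_1$ is not reciprocal, and we take $v=w_1$.

We may assume $u$ and $v$ are monic. They have no positive roots, so $u(0)=v(0)=1$. Hence $W=u\widetilde v=\sum b_jx^j$ is monic of degree $n$, has $b_0=1$, and satisfies \eqref{eq:mate}. The coefficient of $x^n$ in \eqref{eq:mate} gives $\|W\|^2=\|F\|^2=r+2$, while $W(1)=F(1)=r+2$. So $\sum b_j(b_j-1)=0$, every $b_j$ is $0$ or $1$, and $W\in\Nnr$.
\end{proof}

Next is a standard Gaussian bound for lattice points, adapted to a triangular basis. Put $\vartheta(t)=\sum_{j\in\mathbb Z}e^{-tj^2}$. If $z=e^{-t}\le1/2$, then
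\begin{equation}\label{eq:theta}
\vartheta(t)\le1+2z+2z^2\le e^{2z}.
\end{equation}

\begin{lemma}\label{lem:tri}
Let $g,h\in\mathbb C[[x]]$ with $g(0)\ne0$, let $N$ be a positive integer, and let $R,t>0$. Consider the $y\in\mathbb Z[x]$ of degree $<N$ for which the squared moduli of the first $N$ coefficients of $gy+h$ have sum at most $R$. Their number is at most
\[
\exp\big(tR/|g(0)|^{2}\big)\,\vartheta(t)^{N}.
\]
\end{lemma}

\begin{proof}
Write $y=\sum y_ix^i$. The coefficient of $x^i$ in $gy+h$ is $g(0)(y_i+\gamma_i)$, where $\gamma_i$ depends only on $y_0,\dots,y_{i-1}$. By Poisson summation, $\sum_{j\in\mathbb Z}e^{-t|j+\gamma|^2}\le\vartheta(t)$ for every $\gamma\in\mathbb C$. Summing over $y_{N-1},y_{N-2},\dots,y_0$ in this order gives
\[
\sum_{y}\exp\Big(-t\sum_{i<N}|y_i+\gamma_i|^2\Big)\le\vartheta(t)^N.
\]
Each $y$ being counted contributes at least $\exp(-tR/|g(0)|^2)$ to the left side.
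\end{proof}

Smyth \cite{smyth} proved that if $v\in\mathbb Z[x]$ is irreducible and non-reciprocal with $v(0)\ne0$, then $M(v)\ge1.3247\ldots$, the real root of $x^3-x-1$. In particular, $M(v)^2>7/4$. We use this to show that such a $v$ has few multiples of the shape we are studying.

\begin{lemma}\label{lem:coset}
Let $v\in\mathbb Z[x]$ be monic, irreducible and non-reciprocal with $v(0)\ne0$. Let $G\in\mathbb Z[x]$, let $\varepsilon=\pm1$, and let $I$ be a set of $\ell$ consecutive positive integers. Let $0<j<\ell$ and $\rho=j/\ell$. Then the proportion of $j$-element sets $S\subseteq I$ for which $v$ divides $G+\varepsilon\sum_{s\in S}x^s$ is at most
\[
\min\big\{(e\rho^{1/10})^{j},\ (\ell+1)e^{-\ell H(\rho)/10}\big\}.
\]
\end{lemma}

\begin{proof}
To each such $S$ attach $E=\sum_{s\in S}x^{s-\min I}$. We may assume there is at least one such polynomial, say $E_0$. Every other one is $E_0+vy$ with $y\in\mathbb Z[x]$ of degree $<\ell$. With $J=1+x+\cdots+x^{\ell-1}$ and $\sigma=\rho(1-\rho)$, we have $\|E-\rho J\|^2=\ell\sigma$.

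Form $g$ from $v$ by replacing each factor $x-\alpha$ having $|\alpha|<1$ with $1-\overline\alpha x$. Then $|g(0)|=M(v)$, and the rational function $g/v$ has modulus $1$ on the unit circle. Hence
\[
(E-\rho J)\,g/v=gy+(E_0-\rho J)\,g/v
\]
has mean square $\ell\sigma$ on that circle. Let $h$ be the part with nonnegative exponents of the Fourier series of the last term. Apply Lemma~\ref{lem:tri} with $N=\ell$, $R=\ell\sigma$ and $e^{-t}=\sigma/4$, and put $\Lambda=\log(1/\sigma)\ge\log4$. By \eqref{eq:theta} and Smyth's theorem, the logarithm of the number of sets $S$ is at most
\[
\ell\sigma\Big(\frac47(\Lambda+\log4)+\frac12\Big)\le\ell\sigma\Big(\frac47\Lambda+1.3\Big)\le0.9\,\ell\sigma(\Lambda+1).
\]
Since $\log(1/z)\ge1-z$ for $z>0$, we also have
\[
H(\rho)=\sigma\Lambda+\rho^2\log\frac1\rho+(1-\rho)^2\log\frac1{1-\rho}\ge\sigma(\Lambda+1).
\]
So there are at most $e^{0.9\ell H(\rho)}$ sets $S$. The first bound in the lemma follows from $\ell H(\rho)\le j\log(e/\rho)$ and $\binom\ell j\ge\rho^{-j}$. The second follows from $\binom\ell j\ge e^{\ell H(\rho)}/(\ell+1)$.
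\end{proof}

\section{Mates that agree outside a window}\label{sec:window}

In this section $n\ge200$. Set
\[
L=\lceil0.47n\rceil\qquad\text{and}\qquad d=n-2L,\qquad\text{so that}\qquad 0<7d<L.
\]
The \textit{window} is the set of slots $L,L+1,\dots,n-L$. The \textit{outer part} of a member of $\Nnr$ is the list of its coefficients outside the window. The proof of the next lemma is the backtracking procedure of Skiena, Smith and Lemke \cite{ssl}, stopped at the edge of the window.

\begin{lemma}\label{lem:forks}
As $F$ runs over the members of $\Nnr$ with a given outer part, the mates of $F$ have at most $2^{\kappa}$ different outer parts in all.
\end{lemma}

\begin{proof}
Let $W=\sum b_ix^i$ be such a mate. For $0<i<L$, the coefficient of $x^i$ in $F\widetilde F$ depends only on the outer part of $F$. By \eqref{eq:mate}, it equals
\[
b_i+b_{n-i}+\sum_{0<a<i}b_{a}b_{n-i+a}.
\]
Thus $b_i+b_{n-i}$ is determined by the pairs $(b_a,b_{n-a})$ with $a<i$. If this sum is $0$ or $2$, then $(b_i,b_{n-i})$ is determined. If it is $1$, there are two choices, and exactly one of $i$ and $n-i$ is a mark of $W$. As $W$ has $\kappa$ marks, its outer part is specified by at most $\kappa$ successive binary choices.
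\end{proof}

A \textit{class} is a nonempty set consisting of all pairs $(F,W)$ in which $W$ is a mate of $F$ and the outer parts of $F$ and $W$ are prescribed. For a polynomial $E$ of degree at most $d$, put $E^*=x^dE(1/x)$. The following lemma is the heart of the paper.

\begin{lemma}\label{lem:class}
For every class, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There are two monic irreducible non-reciprocal polynomials in $\mathbb Z[x]$, with nonzero constant terms and possibly equal, such that every $F$ occurring in the class is divisible by one of them.
\item There are a pair $(F_1,W_1)$ in the class and a nonzero $q\in\mathbb Q(x)[X,Y]$ of total degree at most $2$ such that every $F$ occurring in the class satisfies $q(E,E^*)=0$, where $F=F_1+x^LE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair $(F,W)$ \textit{short} if $W/F$ or $\widetilde W/F$ is a quotient of two polynomials of degree at most $3d$.

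Suppose first that every pair in the class is short. The power series of $W/F$ modulo $x^L$ is the same throughout the class, and so is that of $\widetilde W/F$. Since $6d<L$, two quotients of polynomials of degree at most $3d$ whose power series agree modulo $x^L$ are equal. Hence at most two rational functions account for the shortness of all the pairs. Each of them, in lowest terms, has a non-constant denominator, because $F$, $W$ and $\widetilde W$ are monic of degree $n$ and $F\notin\{W,\widetilde W\}$. Choose a monic irreducible factor of each denominator. It divides the corresponding polynomials $F$, and it is non-reciprocal by the last assertion of Lemma~\ref{lem:mate}. So (i) holds.

Now suppose that some pair $(F_1,W_1)$ in the class is not short. We work in the four-dimensional space of $2\times2$ matrices over $K=\mathbb Q(x)$, with the non-degenerate symmetric bilinear form
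\[
\langle\mathbf X,\mathbf Y\rangle=\det(\mathbf X+\mathbf Y)-\det\mathbf X-\det\mathbf Y.
\]
For a pair in the class, write $F=F_1+x^LE$ and $W=W_1+x^LD$, where $E$ and $D$ have degree at most $d$. Then $\widetilde F=\widetilde F_1+x^LE^*$ and $\widetilde W=\widetilde W_1+x^LD^*$. Put
\[
\mathbf Z=x^{-L}\begin{pmatrix}F_1&W_1\\ \widetilde W_1&\widetilde F_1\end{pmatrix}
\qquad\text{and}\qquad
\mathbf E=\begin{pmatrix}E&D\\ D^*&E^*\end{pmatrix}.
\]
By \eqref{eq:mate}, $\det\mathbf Z=\det(\mathbf Z+\mathbf E)=0$, and so
\begin{equation}\label{eq:quadric}
\langle\mathbf Z,\mathbf E\rangle+\det\mathbf E=0.
\end{equation}

We will use the following observation twice.
\begin{itemize}
\item[$(*)$] No nonzero matrix $\mathbf B$ whose entries are polynomials of degree at most $3d$ satisfies $\det\mathbf B=\langle\mathbf Z,\mathbf B\rangle=0$.
\end{itemize}
Indeed, for such a $\mathbf B$ we could write $\mathbf Z=\mathbf u\mathbf v^{T}$ and $\mathbf B=\mathbf u'\mathbf v'^{\,T}$ with nonzero column vectors, and then
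\[
0=\det(\mathbf Z+\mathbf B)=\det(\mathbf u,\mathbf u')\det(\mathbf v,\mathbf v').
\]
So either $(F_1,W_1)$ would be proportional to a nonzero row of $\mathbf B$, or $(F_1,\widetilde W_1)$ would be proportional to a nonzero column of $\mathbf B$. In both cases $(F_1,W_1)$ would be short.

Let $V$ be the $K$-span of the matrices $\mathbf E$ arising from the class. We claim that $\dim V\le2$. If not, choose three independent matrices $\mathbf E$. Then \eqref{eq:quadric} gives three independent linear equations for the four entries of $\mathbf Z$, with coefficients of degree at most $d$ and constant terms of degree at most $2d$. Let $\Delta$ be a nonzero $3\times3$ minor of the coefficient matrix, and let $z$ be the entry of $\mathbf Z$ belonging to the omitted column. Cramer's rule gives
\[
\Delta\,\mathbf Z=\mathbf A+z\mathbf B,
\]
where the entries of $\mathbf A$ and $\mathbf B$ are polynomials of degree at most $4d$ and $3d$, respectively, and one entry of $\mathbf B$ is $\Delta$. Taking determinants,
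\[
(\det\mathbf B)\,z^2+\langle\mathbf A,\mathbf B\rangle\,z+\det\mathbf A=0.
\]
Now $x^Lz$ is a polynomial with constant term $1$. Multiplying the last equation by $x^{2L}$ shows that $x^L$ divides $\det\mathbf B$. The latter has degree at most $6d<L$, so it is zero. Multiplying instead by $x^L$ now shows that $x^L$ divides $\langle\mathbf A,\mathbf B\rangle$. This has degree at most $7d<L$, so it too is zero. Therefore
\[
\Delta\langle\mathbf Z,\mathbf B\rangle=\langle\mathbf A,\mathbf B\rangle+2z\det\mathbf B=0,
\]
contrary to $(*)$. This proves the claim.

Consider the linear map $V\to K^2$ that takes a matrix to its two diagonal entries. If it is not onto, then all the points $(E,E^*)$ lie on a line, and (ii) holds. If it is onto, then it is an isomorphism. The function $\mathbf X\mapsto\langle\mathbf Z,\mathbf X\rangle+\det\mathbf X$ on $V$ is then a polynomial $q$ of degree at most $2$ in the diagonal entries, and $q(E,E^*)=0$ by \eqref{eq:quadric}. If $q$ were zero, its linear and quadratic parts would both vanish, and any nonzero $\mathbf E$ from the class would contradict $(*)$. So (ii) holds again.
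\end{proof}

Split the window into a left interval $I_1$ and a right interval $I_2$, as nearly equal in length as possible. Each contains at least $n/40$ slots.

\begin{lemma}\label{lem:conic}
Fix the outer part of $F$ and the numbers $j_1$ and $j_2$ of its marks in $I_1$ and $I_2$. Let $N_i=\binom{|I_i|}{j_i}$ and $N=\min\{N_1,N_2\}$. Of these $N_1N_2$ polynomials $F$, the proportion occurring in a given class of type (ii) is at most $2N^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $F_1$ has the given outer part. Write $E=E_1+E_2$, where $x^LE_i$ is supported on $I_i$. Then $E_1$ and $E_2$ are independent, and $E_i$ is uniform on a set of size $N_i$. The map $E\mapsto(E,E^*)$ is additive and injective. Over an algebraic closure of $\mathbb Q(x)$, the curve $q=0$ is an irreducible conic or a union of at most two lines.

Consider a line. If $G\ne0$ is the difference of two values of $E$ giving points on it, then $G^*/G$ is the slope of the line. The order of $G^*/G$ at $x=0$ is $d-\deg G-\ord_0G$, so $\deg G+\ord_0G$ is the same for all such $G$. Thus we cannot have one such $x^LG$ supported on $I_1$ and another supported on $I_2$. It follows that, on the line, either $E_1$ determines $E_2$ or $E_2$ determines $E_1$. Each line therefore accounts for a proportion at most $1/N$.

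Now suppose the curve is an irreducible conic, and let $\beta$ be the probability that $(E,E^*)$ lies on it. For a vector $\mathbf w\ne0$, the polynomial $q(\mathbf z+\mathbf w)-q(\mathbf z)$ has degree at most $1$. It is not zero, since the conic contains no line. So the conic meets its translate by $\mathbf w$ in at most two points. Hence, for $E_1\ne E_1'$, at most two values of $E_2$ put both $E_1+E_2$ and $E_1'+E_2$ on the conic. Taking $E_1'$ to be an independent copy of $E_1$ and using the Cauchy--Schwarz inequality, we get
\[
\beta^2\le\Pr\big(E_1+E_2\text{ and }E_1'+E_2\text{ both give points on the conic}\big)\le\frac1{N_1}+\frac2{N_2}\le\frac3N.
\]
In either case the proportion is at most $2N^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:sparse}
There is an absolute constant $\rho_0>0$ such that, if $1\le\kappa\le\rho_0n$, then $F$ has a mate with probability at most $4e^{-\kappa/3200}$.
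\end{lemma}

\begin{proof}
Define $\rho_0$ by $e(40\rho_0)^{1/10}=4^{-80}$. The hypothesis then implies $n\ge200$. Each $j_i$ has mean at least $\kappa/40$. By Hoeffding's inequality for sampling without replacement \cite{hoeffding}, $\Pr(j_i<\kappa/80)\le e^{-\kappa/3200}$.

Condition on the outer part of $F$ and on values $j_1,j_2\ge\kappa/80$, and note that $j_i/|I_i|\le40\rho_0$. For a class of type (i), we condition further on the marks in $I_2$ and apply Lemma~\ref{lem:coset} on $I_1$ to each of the two polynomials. This shows that $F$ occurs in the class with probability at most $2\cdot4^{-80j_1}\le2\cdot4^{-\kappa}$. For a class of type (ii), we have $N_i\ge(40\rho_0)^{-j_i}\ge4^{2\kappa}$, so Lemma~\ref{lem:conic} gives the same bound. By Lemma~\ref{lem:forks}, at most $2^\kappa$ classes are relevant. Hence $F$ has a mate with probability at most $2e^{-\kappa/3200}+2\cdot2^{-\kappa}$.
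\end{proof}

\section{The proof of Theorem~\ref{thm:nonrec}}\label{sec:nonrec}

It remains to treat $\kappa>\rho_0n$ and to prove the bound $O(\kappa^6/n)$. For the first task we count polynomials of small Mahler measure. The bound of Dubickas and Konyagin \cite{dk} for this count is at least exponential in the degree, and we need a subexponential one. We use a smooth majorant of $\log|1-e^{i\theta}|$, a familiar device in work on the distribution of roots (see, for example, \cite{cv}).

\begin{lemma}\label{lem:count}
The number of nonzero $v\in\mathbb Z[x]$ with $\deg v\le n$ and $M(v)\le n^{1/3}$ is $e^{o(n)}$.
\end{lemma}

\begin{proof}
Let $m=\lceil n/\sqrt{\log n}\,\rceil$ and $\eta=2\pi/m$, and put
\[
\psi(\theta)=|1-e^{i\theta}|^2+4\eta^2\qquad\text{and}\qquad\lambda(\theta)=\tfrac12\log\psi(\theta).
\]
From $|\psi'|\le2\sqrt\psi$ and $|\psi''|\le2$ we get $\lambda''\ge-3/\psi$. The function $\sqrt\psi$ is $1$-Lipschitz and at least $2\eta$. So on an interval of length $\eta$ containing $\theta$, we have $\psi\ge\psi(\theta)/4$ and hence $\lambda''\ge-12/\psi(\theta)$. Interpolating $\lambda$ linearly between the ends of such an interval therefore gives a value at $\theta$ of at least $\lambda(\theta)-3\eta^2/(2\psi(\theta))$. On the other hand,
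\[
\log|1-e^{i\theta}|=\lambda(\theta)+\frac12\log\Big(1-\frac{4\eta^2}{\psi(\theta)}\Big)\le\lambda(\theta)-\frac{2\eta^2}{\psi(\theta)}.
\]
Consequently, if $|\beta|=1$, the function $\theta\mapsto\log|1-\beta e^{i\theta}|$ is bounded above by a convex combination of the functions $\lambda(\theta-j\eta)$, $1\le j\le m$. Averaging against the Poisson kernel extends this to $|\beta|<1$.

We can write $|v(e^{i\theta})|=M(v)\prod_{k=1}^n|1-\beta_ke^{i\theta}|$ with all $|\beta_k|\le1$, allowing $\beta_k=0$. Hence there are $c_j\ge0$ with sum $n$ such that
\begin{equation}\label{eq:major}
\log|v(e^{i\theta})|\le\log M(v)+\sum_{j=1}^mc_j\lambda(\theta-j\eta)\qquad\text{for all }\theta.
\end{equation}
Let $N=\lceil\log n\rceil$. Round each partial sum $c_1+\cdots+c_j$ down to a multiple of $1/N$. The results are the partial sums of nonnegative multiples $c_j'$ of $1/N$ with sum $n$. The total variation of $\lambda$ over a period is $\log(1+\eta^{-2})=O(N)$. By partial summation, replacing the $c_j$ with the $c_j'$ changes the right side of \eqref{eq:major} by $O(1)$. The number of possible vectors $(c_j')$ is at most
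\[
\binom{nN+m}{m}=\exp\big(O(m\log\log n)\big)=e^{o(n)}.
\]

Define $b>1$ by $b+1/b=2+4\eta^2$. Then $\log b\le2\eta$ and $\psi(\theta)=b\,|1-e^{i\theta}/b|^2$. The function
\[
g(x)=\prod_{j=1}^m\big(1-e^{-ij\eta}x/b\big)^{-c_j'}
\]
is analytic on the closed unit disc, has $g(0)=1$, and depends only on $(c_j')$. On the unit circle,
\[
\log|gv|\le\log M(v)+n\eta+O(1)\le\tfrac13\log n+O\big(\sqrt{\log n}\,\big).
\]
So $\|gv\|^2\le n^{3/4}$ for large $n$. Lemma~\ref{lem:tri} with $h=0$ and $t=\log n$, together with \eqref{eq:theta}, shows that each $g$ arises from $O(\exp(n^{3/4}\log n))$ polynomials $v$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:few}
The probability that $F$ has a mate is $O(\kappa^6/n)$.
\end{lemma}

\begin{proof}
If $\kappa=0$, then $\Nnr$ has only one member, so assume $\kappa\ge1$. List the marks of $F$ in random order as $s_1,\dots,s_\kappa$. Say that $F$ is \textit{spread} if
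\[
|c_0n+c_1s_1+\cdots+c_\kappa s_\kappa|>3\kappa^2
\]
for all integers $c_i$ with $|c_0|\le2$ and $1\le|c_1|+\cdots+|c_\kappa|\le4$. There are $O(\kappa^4)$ such conditions. Each fails with probability $O(\kappa^2/n)$, as one sees by fixing all the marks except one with $c_i\ne0$. It suffices to show that a spread $F$ has no mate.

Let $F$ be spread, with set of marks $S$, and let $W\in\Nnr$ satisfy $W\widetilde W=F\widetilde F$ and have set of marks $T$. List the multisets $S\cup(n-S)$ and $T\cup(n-T)$ in increasing order as $(p_j)$ and $(p_j')$. The $p_j$ are more than $3\kappa^2$ apart. Put
\[
U=\sum_iu_ix^i=\sum_j\big(x^{p_j}-x^{p_j'}\big),\qquad\text{so that}\qquad u_i=u_{n-i}.
\]
For $0<k<n$, let $R(k)$ be the number of ways of writing $k$ as a difference of two elements of $T$, minus the corresponding number for $S$. Substituting \eqref{eq:marks} into $W\widetilde W=F\widetilde F$, we find that
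\begin{equation}\label{eq:R}
R(k)\text{ is the coefficient of }x^{n-k}\text{ in }\varepsilon F_0U.
\end{equation}
We claim that
\begin{equation}\label{eq:near}
|p_j-p_j'|\le\kappa^2\text{ for all $j$, and $R(k)=0$ unless $k$ is within $\kappa^2$ of some $p_j$.}
\end{equation}
If $F_0=1+x^n$, then $R(k)=u_k$. Were some $u_k$ negative, both $k$ and $n-k$ would be differences of elements of $S$, which is impossible for a spread $F$. Since $U(1)=0$, we get $U=0$, and \eqref{eq:near} holds. If instead $F_0=1+x+\cdots+x^n$, then $-R(k)=u_1+\cdots+u_{n-k}$. This vanishes unless $n-k$ lies between some $p_j$ and $p_j'$, and
\[
\sum_j|p_j-p_j'|=\sum_{0<k<n}|R(k)|\le2\binom\kappa2.
\]
As the set of the $p_j$ is symmetric about $n/2$, we again obtain \eqref{eq:near}.

By \eqref{eq:near} and the spacing of the $p_j$, we can write $T=\{t_1,\dots,t_\kappa\}$ with each $t_a$ within $\kappa^2$ of $s_a$ or of $n-s_a$. Suppose that $t_a$ is near $s_a$ while $t_b$ is near $n-s_b$. Then $k=|t_a-t_b|$ is within $2\kappa^2$ of $|s_a+s_b-n|$. As $F$ is spread, $k$ is not a difference of elements of $S$, so $R(k)>0$. For the same reason, $k$ is not within $\kappa^2$ of any $p_j$. This contradicts \eqref{eq:near}.

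After replacing $W$ by $\widetilde W$ if necessary, we therefore have $|t_a-s_a|\le\kappa^2$ for all $a$. Now $R(k)\ne0$ would put $k$ within $2\kappa^2$ of some $s_a-s_b$ and within $\kappa^2$ of some $p_j$, which is impossible. Hence $R$ vanishes identically. Then \eqref{eq:R} gives $U=0$, so $t_a=s_a$ for all $a$, and $W=F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonrec}]
By Lemmas~\ref{lem:mate}, \ref{lem:sparse} and \ref{lem:few}, we need only prove the exponential bound when $\kappa>\rho_0n$ and $n$ is large. We have $M(F)\le\sqrt{n+1}$. So if $F$ has two monic irreducible non-reciprocal factors, then one of them, say $v$, satisfies $M(v)\le(n+1)^{1/4}\le n^{1/3}$. Lemma~\ref{lem:count} leaves $e^{o(n)}$ possibilities for $v$. By Lemma~\ref{lem:coset}, applied to the set of all slots, each divides $F$ with probability at most $ne^{-(n-1)H(\rho_0)/10}$. Summing over $v$ completes the proof.
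\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:turn}]
A set with the same multiset of differences as $X$ has the same cardinality and diameter. After a translation, it is the set of exponents of some $W\in\Nnr$ with $W\widetilde W=F\widetilde F$, where $F=\sum_{a\in X}x^a$. Now apply Lemma~\ref{lem:mate} and Theorem~\ref{thm:nonrec}.
\end{proof}

\section{The proof of Theorem~\ref{thm:noncyc}}\label{sec:noncyc}

We use Dobrowolski's theorem \cite{dob} in the following form. If $w\ne x$ is monic, irreducible and non-cyclotomic of degree at most $2n$, then $\log M(w)\gg(\log n)^{-3}$. We combine it with the elimination of one monomial between $F$ and $\widetilde F$, a standard step in the study of lacunary polynomials.

\begin{lemma}\label{lem:rec}
The probability that $F$ has an irreducible reciprocal factor that is not cyclotomic is $O((\log n)^4/n)$.
\end{lemma}

\begin{proof}
If $\kappa=0$, then $F$ is a product of cyclotomic polynomials. Otherwise, list the marks in random order and condition on all but the last. Then $F=G+\varepsilon x^s$, where $G$ is a fixed $0,1$-polynomial of degree $n$ with $G(0)=1$, and $s$ is uniform on a set of at least $n/2$ slots.

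Let $w$ be a monic factor of the stated kind, and let $\alpha$ be a root of $w$. Then $1/\alpha$ is a root as well, so
\[
G(\alpha)=-\varepsilon\alpha^{s}\qquad\text{and}\qquad G(1/\alpha)=-\varepsilon\alpha^{-s}.
\]
Hence $w$ divides $G\widetilde G-x^n$. This polynomial does not depend on $s$. It is monic of degree $2n$, has constant term $1$, and has Mahler measure at most $(n+1)^2$. By Dobrowolski's theorem, it has $O((\log n)^4)$ non-cyclotomic irreducible factors. For each of them, the equation $G(\alpha)=-\varepsilon\alpha^s$ holds for at most one $s$, since $\alpha$ is neither zero nor a root of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noncyc}]
If the conclusion fails for $F$, then $F$ has a factor as in Lemma~\ref{lem:rec} or has a reducible non-reciprocal part. Considering $\kappa\le c^{-1}\log n$ and $\kappa>c^{-1}\log n$ separately, we see that the bound in Theorem~\ref{thm:nonrec} is always $O((\log n)^6/n)$.
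\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

Only the cyclotomic factors $\Phi_m$ remain. Since $F(1)>0$, the case $m=1$ does not occur.

\begin{lemma}\label{lem:cyc}
If $\kappa\ge1$, then the probability that $\Phi_m\mid F$ for some $m\ge3$ is $O(1/\kappa+(\log n)/n)$.
\end{lemma}

\begin{proof}
We may assume that $\kappa$, and hence $n$, is large. Let $\zeta=e^{2\pi i/m}$.

First let $m>\kappa$, and put $\mu=\min\{m,n\}$. List the marks in random order and condition on all but the last three. There are at least $(n/2)^3$ equally likely triples $(s_1,s_2,s_3)$, and $F(\zeta)=0$ prescribes the value $\gamma$ of $\zeta^{s_1}+\zeta^{s_2}+\zeta^{s_3}$. As $s$ runs over the slots, $\zeta^s$ takes at most $\mu$ values, each at most $2n/\mu$ times. A nonzero complex number is the sum of an ordered pair of points on the unit circle in at most two ways. Treating the case $\zeta^{s_3}=\gamma$ separately, we see that at most $3\mu$ triples of values have sum $\gamma$. So $\Pr(F(\zeta)=0)\le192/\mu^2$. Also, $\Phi_m\mid F$ requires $\phi(m)\le n$ and hence $m\ll n\log n$. The total contribution of $m>\kappa$ is thus $O(1/\kappa+(\log n)/n)$.

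Now let $3\le m\le\kappa$, and put $\tau=\min\{4,\phi(m)\}$. Then $\tau=2$ for $m\in\{3,4,6\}$, and $\tau=4$ otherwise. It is therefore enough to show that
\begin{equation}\label{eq:halasz}
\Pr(F(\zeta)=0)\ll\kappa^{-\tau/2}.
\end{equation}
We follow the Fourier method of Hal\'asz \cite{halasz}, with H\"older's inequality used as in \cite{fjz}.

Let $P=4\lfloor\kappa/400\rfloor$. Draw distinct random slots $a_1,b_1,\dots,a_P,b_P$ in this order, and then draw $\kappa-P$ further slots to serve as marks. Finally, use independent fair coins to make one of $a_k$ and $b_k$ a mark for each $k$. By symmetry, the resulting set of marks is uniform. Put $w_k=\zeta^{b_k}-\zeta^{a_k}$. Divide the indices $k$ into consecutive groups of four, and call a group \textit{good} if its first $\tau$ numbers $w_k$ are linearly independent over $\mathbb Q$.

For any $b$, the differences $\zeta^{b+j+1}-\zeta^{b+j}$ with $0\le j<\tau$ are linearly independent over $\mathbb Q$. So an affine $\mathbb Q$-subspace of dimension less than $\tau$ cannot contain five consecutive powers of $\zeta$. When $b_k$ is drawn, at most $n/100$ slots have been used. Hence, given the earlier draws, $w_k$ avoids any prescribed subspace of dimension less than $\tau$ with probability at least $1/6$. Each group is thus good with conditional probability at least $6^{-4}$. By Chernoff's bound, outside an event of probability $O(\kappa^{-2})$, the number $\ell$ of good groups satisfies $\ell\gg\kappa$.

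Fix draws with this property, and identify $\mathbb Z[\zeta]$ with $\mathbb Z^{\phi(m)}$. By Fourier inversion, the probability over the coins that $F(\zeta)=0$ is at most
\[
\int_{[0,1]^{\phi(m)}}\prod_{k=1}^{P}|\cos(\pi\,\xi\cdot w_k)|\,d\xi.
\]
Keep only the first $\tau$ factors from each good group, and apply H\"older's inequality with exponent $\ell$ to the $\ell$ resulting products. For linearly independent integer vectors $w_k$, the numbers $\xi\cdot w_k$ are independent and uniform modulo $1$. So the integral is at most
\[
\bigg(\int_0^1|\cos\pi t|^{\ell}\,dt\bigg)^{\tau}\le\ell^{-\tau/2}.
\]
This proves \eqref{eq:halasz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F(-1)=0$, then $F$ is reducible. Conversely, a reducible $F$ has a cyclotomic factor or a reducible non-cyclotomic part. Theorem~\ref{thm:noncyc} and Lemma~\ref{lem:cyc} therefore give
\[
\Pr(F\text{ is reducible})=\Pr(F(-1)=0)+O\bigg(\frac1\kappa+\frac{(\log n)^6}{n}\bigg).
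\]
We have $F(-1)=0$ exactly when half of the $r+2$ exponents of $F$ are odd. This is impossible for odd $r$. For even $r$, it means that exactly $k$ of the $d_i$ are odd, where $k=r/2$ if $n$ is odd and $k=r/2+1$ if $n$ is even. There are $\nu=\lfloor n/2\rfloor$ odd slots, so
\[
\Pr(F(-1)=0)=\frac{\binom{\nu}{k}\binom{n-1-\nu}{r-k}}{\binom{n-1}{r}}
=\frac{\binom rk\binom{n-1-r}{\nu-k}}{\binom{n-1}{\nu}}.
\]
Each binomial coefficient $\binom ab$ in the last expression has $|b-a/2|\le1$. By Stirling's formula, it equals $2^a\sqrt{2/(\pi a)}\,(1+O(1/a))$. Hence
\[
\Pr(F(-1)=0)=\sqrt{\frac{2n}{\pi r(n-r)}}\,\bigg(1+O\Big(\frac1\kappa\Big)\bigg),
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bern}]
Let $V=np(1-p)$ and $r=a_1+\cdots+a_{n-1}$. Given $r$, the polynomial is uniform on $\Nnr$. By Chebyshev's inequality, $|r-np|\le V^{9/10}$ outside an event of probability $O(V^{-4/5})$. In this range, $r(n-r)/n\sim V$ and $\kappa\gg V$, so the error term in Theorem~\ref{thm:main} is $o(V^{-1/2})$. Finally, $r$ is even with probability $\frac12+\frac12(1-2p)^{n-1}$, which tends to $\frac12$. The probability of reducibility is therefore asymptotic to $\frac12\sqrt{2/(\pi V)}$.
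\end{proof}

\section{Concluding remarks}\label{sec:end}

We have made no attempt to optimize the constant $c$ or the power of $\log n$. For odd $r$, Theorem~\ref{thm:main} gives an upper bound for the probability of reducibility but not an asymptotic formula.

The restriction to the coefficients $0$ and $1$ is essential in Lemma~\ref{lem:forks}. With coefficients of both signs, the equation $b_i+b_{n-i}=0$ no longer determines $b_i$, so our argument does not cover sparse polynomials with random signs. It also gives no information about the Galois group of $F$ beyond transitivity. It would be interesting to determine that group throughout the range of Theorem~\ref{thm:main}.

\end{document}
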